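\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\dA}{\mathbb A}
\newcommand{\dC}{\mathbb C}
\newcommand{\dF}{\mathbb F}
\newcommand{\dP}{\mathbb P}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dT}{\mathbb T}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\rH}{\mathrm H}
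\newcommand{\tF}{\mathtt F}
\newcommand{\tV}{\mathtt V}
\newcommand{\ol}{\overline}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\spe}{\mathrm{sp}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Ribet's theorem for GU(1,2) at inert primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ribet's theorem removes a prime $p\neq\ell$ from the level of an irreducible modular mod $\ell$ Galois representation which is unramified at $p$, whatever the class of $p$ modulo $\ell$. We prove the corresponding statement for $\GU(1,2)$ at an inert prime $p$. The prime $\ell\ne p$, the cohomological weight and the local component at $p$ are arbitrary, and the weight and the level away from $p$ are preserved. That level has to be sufficiently small only when $\ell$ is $2$, $3$ or $7$. We also determine all the parahoric levels at $p$ from which the residual representation arises.
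\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\ol\rho$ be an irreducible mod $\ell$ Galois representation coming from a newform of level $Np$, where $p\nmid N\ell$ and $\ell$ is odd. Serre predicted that $\ol\rho$ comes from level $N$ if it is unramified at $p$. Mazur's principle gives this when $p\not\equiv1\bmod\ell$, and Ribet \cite{Rib90,Rib91} settled the remaining case with the help of an auxiliary prime. Jarvis \cite{Jar99} and Rajaei \cite{Raj01} extended these results to totally real fields. For unitary groups at split primes, versions of Mazur's principle are due to Helm \cite{Hel06} and Boyer \cite{Boy19a}.

We are concerned with inert primes. Let $F$ be an imaginary quadratic field and let $G=\GU(1,2)$ be the quasi-split unitary similitude group in three variables attached to $F$. Fix a prime $p$ inert in $F$ and a prime $\ell\ne p$. Up to conjugacy $G(\dQ_p)$ has three parahoric subgroups: a hyperspecial one $K_p$, a special non-hyperspecial one $\tilde K_p$, and the Iwahori subgroup $\Iw_p=K_p\cap\tilde K_p$. Fu proved Mazur's principle in this setting.

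\begin{theorem}[{\cite[Theorem 1.2]{Fu22}}]\label{thm:Fu}
Let $K^p\subset G(\dA^{\infty,p})$ be a sufficiently small open compact subgroup. Let $\pi$ be a stable cuspidal automorphic representation of $G(\dA)$ which is cohomological for the trivial coefficient system and has nonzero $K^p$-fixed vectors. Assume that
\begin{enumerate}
\item $\ol\rho_{\pi,\ell}$ is absolutely irreducible and unramified at $p$;
\item $\pi_p$ is an unramified twist of the Steinberg representation;
\item the mod $\ell$ cohomology of the Picard surface of level $K^pK_p$, localized at the maximal ideal of $\pi$, is concentrated in degree $2$;
\item $\ell\nmid(p-1)(p^3+1)$.
\end{enumerate}
Then $\ol\rho_{\pi,\ell}$ comes from a cuspidal automorphic representation of level $K^pK_p$.
\end{theorem}

The level can also be changed by automorphy lifting \cite{BLGGT14}, and Bellovin and Gee \cite{BG19} extended the underlying deformation theory to non-split primes. That method needs a Taylor--Wiles hypothesis on the restriction of $\ol\rho_{\pi,\ell}$ to $F(\zeta_\ell)$, and conditions at the places above $\ell$.

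We show that hypotheses (2), (3) and (4) of Theorem \ref{thm:Fu} can all be dropped. Call $K^p$ \emph{$\ell$-neat} if it has a neat open normal subgroup of index prime to $\ell$. Neat subgroups are $\ell$-neat, and for $\ell\notin\{2,3,7\}$ every $K^p$ is $\ell$-neat (Lemma \ref{lem:neat}).

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
Let $p$ be inert in $F$, let $\ell\neq p$ be any prime, and let $K^p$ be $\ell$-neat. Let $\pi$ be a stable cuspidal automorphic representation of $G(\dA)$ which is cohomological for an irreducible algebraic representation $\xi$ and has nonzero $K^p$-fixed vectors. Assume that
\begin{enumerate}
\item $\ol\rho_{\pi,\ell}$ is absolutely irreducible;
\item $\ol\rho_{\pi,\ell}$ is unramified at $p$.
\end{enumerate}
Then there is a $\xi$-cohomological cuspidal automorphic representation $\tilde\pi$ of $G(\dA)$ with
\[
(\tilde\pi^\infty)^{K^pK_p}\ne0\qquad\text{and}\qquad\ol\rho_{\tilde\pi,\ell}\cong\ol\rho_{\pi,\ell}.
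\]
\end{theorem}

Condition (2) is necessary, and some condition on $K^p$ is necessary when $\ell=2$ (Remark \ref{rem:neat}). Theorem \ref{thm:main} treats the other parahoric levels too. Assuming (1), the representation $\ol\rho_{\pi,\ell}$ comes from level $K^p\Iw_p$ exactly when inertia at $p$ acts unipotently. It comes from level $K^p\tilde K_p$ exactly when $(\ol\rho_{\pi,\ell}(t)-1)^2=0$ for all $t$ in the inertia group. This is the inert analogue of a conjecture made by Helm \cite{Hel06} for split primes.

The arguments of Mazur and Fu end with a comparison of Frobenius eigenvalues at $p$, which says nothing when these eigenvalues coincide. We compare Loewy lengths instead. Let $\fm$ be the maximal ideal of the Hecke algebra attached to $\pi$, and for a Hecke module $V$ let $h(V)$ be the least $n$ with $\fm^nV=0$. For a mod $\ell$ representation $\sigma$ of an open compact subgroup $J\subset G(\dQ_p)$, let $H(J,\sigma)$ be the localized middle cohomology of the Picard surface of level $K^pJ$ with coefficients in $\sigma$. Let $M(J,\sigma)$ be the corresponding space of forms on the definite inner form $G'$ of $G$. Our first step is the inequality
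\[
h(H(J,\sigma))\le h(M(J,\sigma)).
\]
It comes from the supersingular curves at an auxiliary inert prime $q$. Comparing $G$ with $G'$ through such cycles is an idea of Xiao and Zhu \cite{XZ17}. Here no regularity is needed at $q$, and a suitable $q$ exists as soon as $\ol\rho_{\pi,\ell}$ is irreducible. Hypothesis (3) of Theorem \ref{thm:Fu} also follows from irreducibility. For this we adapt to the non-compact surface an argument of Boyer \cite{Boy19b} and Koshikawa \cite{Kos20}.

Suppose now that the level cannot be lowered, so that $M(K_p)=0$. If $M(\tilde K_p)$ vanishes as well, then by Fu's description of the Iwahori special fiber the square of the monodromy operator on $H(\Iw_p)$ has image $M(\Iw_p)$. This image lies in $\fm H(\Iw_p)$, and the inequality above forces $M(\Iw_p)=0$. The harder case is $M(\tilde K_p)\neq0$. The image of monodromy on $H(\tilde K_p)$ is then $M(K_p,\Omega)$, where $\Omega$ is the reduction of the cuspidal unipotent representation of $\mathrm U_3(\dF_p)$. We determine enough of the nearby cycles of $\Omega$, without a semistable model at principal level $p$, to see that $M(\tilde K_p)$ is a subquotient of $H(K_p,\Omega)$. This yields the contradiction
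\[
h(M(\tilde K_p))\le h(H(K_p,\Omega))\le h(M(K_p,\Omega))<h(H(\tilde K_p))\le h(M(\tilde K_p)).
\]
(For $p=2$ and $\ell\geq5$ we use a direct argument instead.) Finally, congruences between types, in the manner of Carayol \cite{Car89}, show that $M(\Iw_p)\ne0$ whatever $\pi_p$ is.

Section \ref{sec:Shimura} sets up the Shimura varieties and the Hecke operators. Section \ref{sec:geometry} studies the special fibers at $p$ and at $q$. The main theorem is proved in Section \ref{sec:proof}.

\subsection{Notation and conventions}
\begin{itemize}
\item We put $G_F=\Gal(F^\ac/F)$. We write $I_p\subset G_F$ for an inertia group at $p$, $c$ for complex conjugation and $\epsilon$ for the $\ell$-adic cyclotomic character. Frobenius elements are geometric.
\item We fix $\dQ_\ell^\ac\cong\dC$ and a sufficiently large finite extension of $\dQ_\ell$, with ring of integers $\cO$ and residue field $k$. From now on we write $\rho_\pi$ for $\rho_{\pi,\ell}$.
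\item We put $G_v=G(\dQ_v)$ and $G^p=G(\dA^{\infty,p})$. The center of $G$ is $Z$, the similitude character is $\mu$, and $G_0=\ker\mu$.
\item The cohomology of a variety is that of its base change to an algebraic closure, and $\chi$ is the Euler characteristic. Tate twists are omitted.
\end{itemize}

\section{Shimura varieties, integral models and Hecke operators}\label{sec:Shimura}

\subsection{Level subgroups and the inner form}
The groups $K_p$ and $\tilde K_p$ fix adjacent vertices of the Bruhat--Tits tree of $G_p$, of valencies $p^3+1$ and $p+1$. Let $G'=\GU(W)$ be the inner form of $G$ attached to a definite hermitian space $W$, and fix an isomorphism $G'(\dA^\infty)\cong G(\dA^\infty)$. For a neat open compact subgroup $K$, let $\Sh_K$ be the Picard surface over $F$ of level $K$, and put $\Sh'_K=G'(\dQ)\backslash G'(\dA^\infty)/K$. A finite-dimensional smooth $k$-representation of $K$ defines local systems on $\Sh_K$ and $\Sh'_K$, which we denote by the same letter.

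\begin{lem}\label{lem:neat}
If $[F(\zeta_\ell):F]>3$, then every $K^p$ is $\ell$-neat. This applies to $\ell=5$, to $\ell\ge11$, and to $\ell=7$ if $F\ne\dQ(\sqrt{-7})$.
\end{lem}

\begin{proof}
By Chebotarev's theorem there is a large prime $v$, split in $F$, whose order modulo $\ell$ exceeds $3$. Then $\ell$ does not divide the order of $G(\dF_v)=\GL_3(\dF_v)\times\dF_v^\times$, and the kernel of $K^p\to G(\dF_v)$ is neat.
\end{proof}

If $K^p$ is only $\ell$-neat, we fix a neat normal subgroup of index prime to $\ell$ and define cohomology at level $K^p$ by taking invariants under the quotient. This operation is exact, and all maps below commute with the quotient group. We may therefore argue as if $K^p$ were neat.

\subsection{Integral models and nearby cycles}\label{ss:models}
Let $S$, $\tilde S$ and $S_0(p)$ be the integral models over $O_{F,(p)}$ of levels $K^pK_p$, $K^p\tilde K_p$ and $K^p\Iw_p$ \cite[\S2]{Fu22}. The first two classify polarized abelian threefolds $A$, respectively $\tilde A$, with $O_F$-action of signature $(1,2)$ and level structure. The $p$-part of the degree of the polarization is $1$, respectively $p^2$. The third classifies suitable isogenies $A\to\tilde A$ of degree $p^2$. There are proper maps $f:S_0(p)\to S$ and $\tilde f:S_0(p)\to\tilde S$, and $S$ is smooth. We use the same letters for the geometric special fibers.

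Let $Y$ be one of these models, of level $K$, and let $L$ be a finite-dimensional smooth $k$-representation of $K$. Although $Y$ is not proper, we have canonically
\begin{equation}\label{eq:LS}
\rH^i(\Sh_K,L)\cong\rH^i(Y,R\Psi L).
\end{equation}
For the regular representation of a finite quotient of $K$ this is \cite[Corollary 4.6]{LS18}, applied to a normalization of $Y$ at deeper level. The general case follows by resolving $L$ by sums of such representations.

As $K^p$ varies, the schemes $S$ form a tower with finite \'etale transition maps and an action of $G^p$. By an \emph{equivariant perverse sheaf} we mean a family of perverse $k$-sheaves on the geometric special fibers, compatible under pullback and equivariant under $G^p$. These form an abelian category whose objects have finite length. Their cohomology at level $K^p$ is functorially a Hecke module. The same applies to the other towers. An object is \emph{punctual} if its support is finite at each level. The functor $R\Psi$ preserves perversity and commutes with Verdier duality \cite[\S4]{Ill94}. In particular $\sigma\mapsto R\Psi\sigma[2]$ is an exact functor from representations of $K_p$ to equivariant perverse sheaves on $S$.

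\subsection{Hecke operators}\label{ss:Hecke}
Let $q\ne\ell$ be an odd prime unramified in $F$, let $w$ be a place above $q$, and let $K=K^qK_q$ with $K_q$ hyperspecial. A double coset of $K_q$ specifies a class of $q$-power quasi-isogenies $A\to A'$, and it acts on cohomology by summing over the targets $A'$. We write $\Phi_w$ for the action of $\Frob_w$.

If $q$ splits, then over $O_{F_w}$ we have $A[q^\infty]=\cG\times\cG^\vee$ with $\cG$ of dimension $1$ and height $3$. Let $T_{w,i}$ be given by the isogenies with multiplier $q^i$ whose kernel meets $\cG$ in a subgroup of $\cG[q]$ of order $q^i$. The Hecke polynomial is
\[
P_w(X)=X^3-T_{w,1}X^2+qT_{w,2}X-q^3T_{w,3}.
\]
If $q$ is inert, let $T_q$ be given by the double coset of $\mathrm{diag}(q,1,q^{-1})$, and let $\ang q$ be given by the isogeny $q:A\to A$. We put
\[
D_q=\ang q^{-1}\Phi_q+(q-1)+q^4\ang q\Phi_q^{-1}-T_q .
\]

\section{The geometry of the special fibers}\label{sec:geometry}

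\subsection{The geometry of $S$ and $S_0(p)$}
Let $T$, $\tilde T$ and $T_0(p)$ be the sets $\Sh'_{K^pJ}$ for $J=K_p$, $\tilde K_p$ and $\Iw_p$. Let $C$ be the Fermat curve of degree $p+1$ over $\dF_p^\ac$. It has genus $(p^2-p)/2$, and $K_p$ acts on it through $\mathrm{PGU}_3(\dF_p)$. Let $S_\spe\subset S_\sss\subset S$ be the superspecial and supersingular loci. Let $\nu:N\to S_\sss$ be the normalization, and let $S^\#$ be the blowup of $S$ along $S_\spe$. We use the following results of \cite[\S\S1--3]{Fu22}, which build on \cite{Vol10} and \cite{dSG18}.

\begin{proposition}\label{prop:Fu}
The following statements hold $G^p$-equivariantly.
\begin{enumerate}
\item There is a map $N\to T$ whose fibers are isomorphic to $C$. The map $\nu$ is an isomorphism away from $S_\spe$. We have $S_\spe\cong\tilde T$ and $\nu^{-1}(S_\spe)\cong T_0(p)$, compatibly with the projections to $T$ and $\tilde T$.
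\item The model $S_0(p)$ is strictly semistable, and its special fiber is the union of three smooth divisors $Y_0,Y_1,Y_2$. Over $S$, there are universal homeomorphisms from $Y_0$ and $Y_1$ to $S^\#$, and $Y_2$ is a $\dP^1$-bundle over $N$.
\item The intersection $Y_{0,1}$ is a $\dP^1$-bundle over $S_\spe$. The maps from $Y_{0,2}$ and $Y_{1,2}$ to $N$ are universal homeomorphisms, and $Y_{0,1,2}\cong T_0(p)$.
\end{enumerate}
\end{proposition}

Let $\Gamma$, $\tilde\Gamma$ and $\Gamma_0$ be the intersections of $G'(\dQ)$ with $K_p$, $\tilde K_p$ and $\Iw_p$. They are dense in these groups by weak approximation, and they are discrete in $G^p$. Thus
\[
T=\Gamma\backslash G^p/K^p,\qquad\tilde T=\tilde\Gamma\backslash G^p/K^p,\qquad T_0(p)=\Gamma_0\backslash G^p/K^p .
\]
In the limit over $K^p$, the group $G^p$ permutes the components of $N$ transitively. The stabilizer of the base component is $\Gamma$. That component is the Deligne--Lusztig curve of the reduction of the self-dual lattice \cite[Theorem 3.10]{Fu22}, so $\Gamma$ acts on it through the action of $K_p$ on $C$.

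Let $U$ be a Sylow $p$-subgroup of $\SU_3(\dF_p)$. It has order $p^3$. In suitable affine coordinates $C$ is given by $x^p+x=y^{p+1}$, and $U$ acts by
\[
(x,y)\mapsto(x+b^py+a,\ y+b),\qquad a,b\in\dF_{p^2},\quad a^p+a=b^{p+1}.
\]
So $C/U\cong\dP^1$, and $U$ acts freely away from the point at infinity. That point has $p^3+1$ translates under $K_p$. Hence \emph{every orbit of $\Gamma$ on $C$ has at least $p^3$ points}.

\subsection{The geometry of $\tilde S$}
For odd $p$ the next lemma is essentially contained in \cite{dSG18} and \cite[\S5]{LTX+22}. We give a proof which works for all $p$.

\begin{lem}\label{lem:Stilde}
The model $\tilde S$ is strictly semistable, and its special fiber is the union of two smooth $G^p$-stable divisors $Z_0$ and $Z_2$. The maps $Y_0\to Z_0$ and $Y_{0,2}\to Z_0\cap Z_2$ induced by $\tilde f$ are universal homeomorphisms. There is an equivariant universal homeomorphism from a $\dP^2$-bundle over $T$ to $Z_2$.
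\end{lem}

\begin{proof}
The action of $O_F$ splits the de Rham homology of $\tilde A$ as $H_0\oplus H_1$. The Hodge filtration consists of a plane $\omega_0\subset H_0$ and a line $\omega_1\subset H_1$ which are orthogonal. In suitable bases the pairing between $H_0$ and $H_1$ is $x_1y_1+x_2y_2+px_3y_3$. Let $R_i\subset H_i$ be its radicals modulo $p$. The local model, which classifies the pairs $(\omega_0,\omega_1)$, is the blowup of $\dP(H_1)$ at the point $R_1$ of the special fiber. This proves the first assertion, with $Z_0=\{R_0\subset\omega_0\}$ and $Z_2=\{\omega_1=R_1\}$. By definition $Y_2=\tilde f^{-1}(Z_2)$.

The remaining maps are proper, so it suffices to check bijectivity on geometric points. Let $\tilde D=\tilde D_0\oplus\tilde D_1$ be the covariant Dieudonn\'e module of $\tilde A$, and let $E=E_0\oplus E_1\supset\tilde D$ be the dual lattice. A point of $S_0(p)$ above $\tilde A$ is a graded Dieudonn\'e lattice $D$ with $pE\subset D\subset\tilde D$, of colength one in each degree, and equal to $p$ times its dual. By definition it lies in $Y_0$ when $D_0=\tV\tilde D_1$. This forces $R_0\subset\omega_0$ and, by duality, $D_1=\tV E_0$. Conversely, if $R_0\subset\omega_0$, these formulas define a lattice between $pE$ and $\tilde D$. It is a Dieudonn\'e lattice because
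\[
\tF D_0=p\tilde D_1\subset D_1,\quad \tV D_0\subset\tV E_0=D_1,\quad\tF D_1=pE_0\subset D_0,\quad\tV D_1\subset\tV\tilde D_1=D_0 .
\]
So $Y_0\to Z_0$ is bijective, and hence so is $Y_{0,2}\to Z_0\cap Z_2$.

The set $T$ classifies $p$-principally polarized threefolds $B$ of signature $(0,3)$. For such a $B$ the kernel of Frobenius is $\alpha_p^3$, so a line in $\Lie B$ gives a subgroup $\Lambda$ of order $p$. The threefold $(B/\Lambda)^\vee$, with the polarization pulled back from $B^\vee$, is a point of $Z_2$. This defines $\dP(\Lie B)\to Z_2$. At a point of $Z_2$ we have $\tV\tilde D_0=pE_1$, and the unique preimage is given by the threefold $B$ with Dieudonn\'e module $\tilde D_0\oplus E_1$.
\end{proof}

\subsection{Congruence relations at an auxiliary prime}
Keep the notation of Section \ref{ss:Hecke}, with $K$ neat. Let $L$ be a finite-dimensional smooth $k$-representation of $K^q$. Let $S_w$ be the geometric special fiber of the smooth model of $\Sh_K$ at $w$. The sheaf $L$ is lisse on this model, and \eqref{eq:LS} holds at $w$ too. So $\rH^i(\Sh_K,L)=\rH^i(S_w,L)$.

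We recall how a Hecke operator at $q$ specializes. The closure of its correspondence in the scheme of quasi-isogenies has proper projections $c_1,c_2$. Each Newton stratum $V\subset S_w$ has the same preimage under $c_1$ and $c_2$. Pullback and trace on nearby cycles therefore define an action on $\rH^i(V,L)$, compatible with restriction from $S_w$. Suppose that, after perfection, $c_1^{-1}(V)$ is a finite disjoint union of graphs of automorphisms $\varphi_j$ of $V$. Then $c_1$ is finite near $V$, and on stalks the trace is multiplication by the local degree. This degree is the number $m_j$ of Hecke translates of a characteristic zero lift of $x\in V$ which specialize into the $j$th graph. If the $m_j$ do not depend on $x$, the operator acts on $\rH^i(V,L)$ as $\sum m_j\varphi_j^*$.

The first lemma is a non-compact form of a result of Boyer; see \cite[Theorem 1.3]{Kos20}.

\begin{lem}\label{lem:split}
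If $q$ splits, then on $\rH^1(\Sh_K,L)$ we have
\[
P_w(X)=(X-\Phi_w)(X-q\Phi_w)(X-q^2T_{w,3}\Phi_w^{-2}).
\]
\end{lem}

\begin{proof}
Let $\ol V\subset S_w$ be the non-ordinary locus. It is a smooth curve, because the Hasse invariant of $\cG$ is a coordinate on the Lubin--Tate deformation space. It is proper, because the cusps are ordinary. Let $j:S_w\to S_w^{\min}$ be the minimal compactification. The ordinary locus $S_w^{\min}\setminus\ol V$ is affine, and $Rj_*L[2]$ lies in perverse degrees $\geq0$. Artin's vanishing theorem gives $\rH^1_c(S_w^{\min}\setminus\ol V,Rj_*L)=0$, so $\rH^1(S_w,L)$ injects into $\rH^1(\ol V,L)$. Since $\ol V$ is smooth, this group injects into $\rH^1(V,L)$, where $V\subset\ol V$ is the dense stratum on which the connected part of $\cG$ has height $2$.

Over the perfection of $V$, the group $\cG$ is the product of its connected and \'etale parts. An isogeny out of $\cG$ is determined by its heights on these parts. Dividing by the kernel of Frobenius induces $a=\Phi_w$. Dividing by the \'etale part of $\cG[q]$ induces an operator $b$ which commutes with $a$. Counting lines and planes in $\dF_q^3$ according to their position relative to a fixed plane, we find
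\[
T_{w,1}=(q+1)a+q^2b,\qquad T_{w,2}=a^2+(q^2+q)ab,\qquad T_{w,3}=a^2b .
\]
Hence $P_w(X)=(X-a)(X-qa)(X-q^2b)$ on $\rH^1(V,L)$.
\end{proof}

The second lemma rests on the $\mu$-ordinary part of the congruence relation studied in \cite{BW06,Ksk14}.

\begin{lem}\label{lem:inert}
If $q$ is inert, there is a map $\rH^0(\Sh'_K,L)\to\rH^2(\Sh_K,L)$, equivariant for prime-to-$q$ Hecke correspondences, whose image contains the image of $D_q$.
\end{lem}

\begin{proof}
Let $V\subset S_w$ be the $\mu$-ordinary locus, the complement of the supersingular locus. Over the perfection of $V$, the group $A[q^\infty]$ is the product of three isoclinic parts of height $2$. A quasi-isogeny in $T_q$ is, up to isomorphism, multiplication by $(q^i,1,q^{-i})$ on the multiplicative, local-local and \'etale parts, with $i\in\{1,0,-1\}$. This is the $i$th iterate of $q^{-1}$ times the $q^2$-Frobenius.

For a lift of $A$ to characteristic zero, the multiplicative part gives an end of the tree of $G_q$. Among the $q^4+q$ vertices at distance two from the Tate module, one is nearer to this end, $q-1$ lie on the same horocycle, and $q^4$ are farther away. These are the multiplicities of $i=1,0,-1$. So $D_q$ acts as zero on $\rH^2(V,L)$.

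It follows that the image of $D_q$ on $\rH^2(S_w,L)$ lies in the image of $\rH^2_{S_w\setminus V}(S_w,L)$. By purity, this group is the space of sections of $L$ on the normalization of the supersingular locus. By Proposition \ref{prop:Fu}(1) for the prime $q$, it is $\rH^0(\Sh'_K,L)$.
\end{proof}

\subsection{Nearby cycles of the Tate--Thompson representation}
We return to the prime $p$. Put
\[
\Omega=\rH^1(C,k),\qquad\cX=R\Psi\Omega[2].
\]
Thus $\Omega$ is a representation of $K_p$ of dimension $p^2-p$. It is the reduction of the Tate--Thompson representation, which is the cuspidal unipotent representation of $\mathrm U_3(\dF_p)$ \cite[\S C.2]{LTX+22}. It is self-dual and trivial on the center, and $\Omega^U=\rH^1(C/U,k)=0$. So $\cX$ is a self-dual equivariant perverse sheaf on $S$.

Let $\delta$ be the constant sheaf on $S_\spe$. A character $\kappa:\Gamma\to k^\times$ defines an equivariant sheaf of rank one on $T$, and hence on $N$. We put $\cN_\kappa=\nu_*\kappa[1]$ and $\cN=\cN_1$. These objects are simple.

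\begin{proposition}\label{prop:X}
Suppose that $p$ is odd or that $\ell=3$. Then every simple constituent of $\cX$ is punctual or isomorphic to $\cN$, and $\delta$ is one of the constituents.
\end{proposition}

We need two lemmas.

\begin{lem}\label{lem:support}
The sheaf $\cX$ is supported on $S_\sss$.
\end{lem}

\begin{proof}
Let $x$ be a $\mu$-ordinary point. Let $\Pi\subset G(\dF_p)$ be the monodromy group of $A[p]$ on the geometric Milnor fiber of $S$ at $x$. Like all geometric monodromy, $\Pi$ lies in $\SU_3(\dF_p)$. It acts trivially on the multiplicative part of $A[p]$, which is an isotropic line. So we may assume $\Pi\subset U$.

By Proposition \ref{prop:Fu}, the fiber $f^{-1}(x)$ consists of two points, and $S_0(p)$ is smooth at both. Their Milnor fibers are therefore connected and acyclic. Hence $\Pi$ has exactly two orbits on $K_p/\Iw_p$. The group $U$ fixes one point of this set and acts simply transitively on the others, so $\Pi=U$. One of the two Milnor fibers upstairs is thus an acyclic Galois cover with group $U$, on which $\Omega$ is constant. We conclude that $(R\Psi\Omega)_x=R\Gamma(U,\Omega)=\Omega^U=0$.
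\end{proof}

\begin{lem}\label{lem:nosub}
No $\cN_\kappa$ is a subobject of $\cX$.
\end{lem}

\begin{proof}
Suppose that $\cN_\kappa\subset\cX$. The quotient is perverse and supported on a curve, so it has no cohomology in degree $-2$. At every neat level $K^p$ we obtain a Hecke equivariant injection
\[
\rH^0(T,\kappa)=\rH^{-1}(S,\cN_\kappa)\hookrightarrow\rH^{-1}(S,\cX)=\rH^1(\Sh_{K^pK_p},\Omega).
\]
Choose a split prime $q\equiv1\bmod\ell$ and take $K^p=K^{p,q}K_q$. Let $\Delta\in k[K_q\backslash G_q/K_q]$ be the discriminant of $P_w$. It is nonzero, since the $T_{w,i}$ are algebraically independent. By Lemma \ref{lem:split} it kills the right-hand side.

The left-hand side is the space of functions on $G^p/K^p$ which transform under $\Gamma$ by $\kappa$. The support of $\Delta$ is a finite union of cosets $g_iK_q$. Since $\Gamma$ is discrete in $G^p$ and embeds in $G(\dA^{\infty,p,q})$, the $g_i$ have distinct images in $\Gamma\backslash G^p/K^p$ when $K^{p,q}$ is small enough. Then $\Delta$ does not kill the left-hand side, a contradiction.
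\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:X}]
\emph{Step 1: the constituents for odd $p$.} Fix a neat level, and put $e=|T|$ and $d=p^2-p+1$. Then $|T_0(p)|=(p^3+1)e$, $|\tilde T|=de$ and $\chi(N)=(3-d)e$. By \eqref{eq:LS}, the weight spectral sequence of $S_0(p)$ and Proposition \ref{prop:Fu},
\[
(p^3+1)\chi(S)=\sum_i\chi(Y_i)-2\sum_{i<j}\chi(Y_{i,j})+3\chi(Y_{0,1,2})=2\chi(S)+3(p^3-1)e .
\]
So $\chi(S)=3e$. In characteristic zero the Euler characteristic of a local system is its rank times that of the base. Therefore
\begin{equation}\label{eq:chi}
\chi(S,\cX)=3(d-1)e<p^3e .
\end{equation}

By Lemma \ref{lem:support}, a simple constituent of $\cX$ is punctual or of the form $\nu_*j_*\cL[1]$, where $\cL$ is a local system on a dense open subset of $N$ and $j$ is the inclusion. By the Grothendieck--Ogg--Shafarevich formula, the Euler characteristic of $\nu_*j_*\cL[1]$ is at least $\mathrm{rank}(\cL)(d-3)e$ plus the number of points where $j_*\cL$ is not lisse. In particular every constituent has nonnegative Euler characteristic.

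A nonempty $G^p$-stable set of points of the tower $N$ has at least $p^3e$ points at our level. So by \eqref{eq:chi} each $j_*\cL$ is lisse, and each punctual constituent is supported on $S_\spe$. Let $n$ be the sum of the ranks of the sheaves $\cL$, and let $m$ be the sum of the ranks of the punctual constituents. Then
\[
3(d-1)=n(d-3)+md .
\]
Here $d=7$ or $d\ge21$. It follows that $n\le4$ and $d\mid3(n-1)$, so $n=1$ and $m=2$.

The unique non-punctual constituent is self-dual, so $\cL^{\otimes2}$ is equivariantly trivial. On the base component $\cL$ is thus given by a class in $\rH^1(C,\dZ/2)$, which is invariant under $\Gamma$. As $p$ is odd, $\rH^1(C,\dZ/2)^U=\rH^1(C/U,\dZ/2)=0$. So $\cL$ is constant on each component, and the constituent is $\cN_\kappa$ for a character $\kappa$ with $\kappa^2=1$.

\emph{Step 2: the constituents for $p=2$ and $\ell=3$.} Now $C$ has genus one. The set $K_p/\Iw_p=C(\dF_4)$ is a torsor under the $3$-torsion of the Jacobian, so it is an affine plane over $\dF_3$. The $k$-valued affine functions on it form an extension
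\begin{equation}\label{eq:aff}
0\to k\to\mathrm{Aff}\to\Omega\to0 .
\end{equation}
Thus $\Omega$ is a subquotient of $k[K_p/\Iw_p]$, and $\cX$ is a subquotient of $Rf_*R\Psi k[2]$. The sheaf $R\Psi k[2]$ on $S_0(p)$ is an iterated extension of shifted constant sheaves on the $Y_i$ and their intersections. By Proposition \ref{prop:Fu}, the perverse constituents of their direct images have two-dimensional support, or are isomorphic to $\cN$, or are supported on $S_\spe$. By Lemma \ref{lem:support} only the last two kinds occur in $\cX$.

Let $\zeta$ generate $\dF_4^\times$. The element $\mathrm{diag}(1,\zeta,\zeta^2)\in\SU_3(\dF_2)$ has no fixed point on the Fermat cubic, so it acts by a nonzero translation. It therefore acts trivially on $\Omega$ and nontrivially on $\mathrm{Aff}$. By strong approximation the geometric monodromy group is all of $\SU_3(\dF_2)$. So \eqref{eq:aff} is a non-split extension of local systems, and $\rH^{-1}(S,\cX)\ne0$. Hence $\cX$ is not punctual. We put $\kappa=1$ in this case.

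\emph{Step 3: the punctual part.} Let $\cP\subset\cX$ be the largest punctual subobject. By Steps 1 and 2, $\cX/\cP$ contains $\cN_\kappa$. Its preimage $\cX'\subset\cX$ is an extension of $\cN_\kappa$ by $\cP$. Consider the connecting map of ordinary cohomology sheaves
\[
\partial:\nu_*\kappa=\cH^{-1}(\cN_\kappa)\longrightarrow\cH^0(\cP)=\cP .
\]
If $\partial$ were zero, the map $\cH^{-1}(\cX')[1]\to\cX'$ would split the extension, contrary to Lemma \ref{lem:nosub}. Taking stalks at the base superspecial point $s$, we get a nonzero map of $\tilde\Gamma$-modules
\[
\partial_s:\Ind_{\Gamma_0}^{\tilde\Gamma}\kappa\longrightarrow\cP_s .
\]

If $p=2$, the source is the permutation module of $\mathfrak S_3$ on $\dP^1(\dF_2)$ in characteristic $3$. Its only simple quotient is trivial. So $\delta$ is a constituent of $\cP$, and we are done.

Let $p$ be odd. If $\cP$ had rank $2$, then $\cN_\kappa$ would be a quotient of $\cX$. By self-duality it would also be a subobject, contrary to Lemma \ref{lem:nosub}. So $\cP_s$ is a character $\tilde\kappa$ of $\tilde\Gamma$, and $\partial_s\neq0$ shows that $\kappa$ and $\tilde\kappa$ agree on $\Gamma_0$.

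Let $\Gamma^*\subset G'(\dQ)$ be the subgroup on which $\mu$ is a $p$-adic unit. It acts on the tree with an edge as fundamental domain, so $\Gamma^*=\Gamma*_{\Gamma_0}\tilde\Gamma$ \cite[I.4]{Ser80}. Hence $\kappa$ and $\tilde\kappa$ extend to a character $\kappa^*$ of $\Gamma^*$. The group $\SU(W)(\dQ)$ has no proper noncentral normal subgroup \cite[Theorem 9.5]{PR94}, so $\kappa^*$ is trivial on it. The scalars $O_{F,(p)}^\times\subset G^p$ act trivially on the tower $S$. They act trivially on $\cX$ because $\Omega$ has trivial central character. So $\kappa^*$ is trivial on scalars as well.

For $\gamma\in\Gamma^*$, the element $u=\gamma\mu(\gamma)/\det\gamma$ is unitary, and $u^3/\det u$ lies in $\SU(W)(\dQ)$. Therefore $(\kappa^*)^3=1$. Since $\kappa^2=1$, we get $\kappa=1$. Finally $\tilde\kappa$ is trivial on $\Gamma_0$, whose conjugates generate $\tilde\Gamma$. So $\tilde\kappa=1$, that is, $\cP=\delta$.
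\end{proof}

\section{Level lowering}\label{sec:proof}

\subsection{Automorphic and Galois representations}\label{ss:auto}
Fix an irreducible algebraic representation $\xi$ of $G$. We have $G(\dA)=Z(\dA)G_0(\dA)$, and likewise for $G'$, so Rogawski's classification applies to both groups. We use the following facts. For (A) and (B) see \cite[Chapters 13, 14]{Rog90}, \cite{Rog92} and \cite{BR92}, and for compatibility at $p$ see \cite{Shi11}.

\begin{enumerate}
\item[(A)] Each $\xi$-cohomological discrete automorphic representation $\pi$ of $G$ or $G'$ has a semisimple Galois representation $\rho_\pi:G_F\to\GL_3(\dQ_\ell^\ac)$. At split places $w\nmid2\ell$ where $\pi$ is unramified, $P_w$ specializes to the characteristic polynomial of $\rho_\pi(\Frob_w)$. The representation $\rho_\pi$ is reducible unless $\pi$ is stable, that is, has cuspidal base change.

The stable representations of $G$ and of $G'$ have the same finite parts, and they have multiplicity one. They remain automorphic if $\pi_p$ is replaced by another member of its $L$-packet. If $\rho_\pi$ is irreducible, the $\pi^\infty$-part of the interior $\rH^2$ of $\Sh_K$ with coefficients in $\xi$ is $(\pi^\infty)^K\otimes\rho_\pi$.

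\item[(B)] We have $\rho_\pi=\rho_\pi^0\otimes z_\pi\epsilon^{-1}$, where $z_\pi$ corresponds to the central character of $\pi$ by class field theory, $(\rho^0_\pi)^c\cong(\rho^0_\pi)^\vee$ and $\det\rho_\pi^0=z_\pi^c/z_\pi$. Let $q\nmid2\ell$ be an inert prime where $\pi$ is unramified. Then $\ang q$ acts by $z_\pi(\Frob_q)$, the eigenvalues of $\rho_\pi^0(\Frob_q)$ have the form $\alpha,1,\alpha^{-1}$, and $T_q$ acts by $q^2(\alpha+\alpha^{-1})+q-1$.

For stable $\pi$, the restriction of $\rho_\pi^0$ to the Weil group of $F_p$ has the same semisimplification as the parameter of $\pi_p|_{G_0(\dQ_p)}$. (Depending on normalizations one takes the dual parameter here, which changes nothing below.)

\item[(C)] An irreducible representation of $G_p$ with $\tilde K_p$-fixed vectors and no $K_p$-fixed vectors has unramified semisimple parameter, with Frobenius eigenvalues $-p,1,-p^{-1}$. An unramified representation with generic base change is a full principal series, so it has $\tilde K_p$-fixed vectors. See \cite[\S3.6]{BG06} or \cite[\S4.2]{Fu22}.

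\item[(D)] Each tempered $L$-packet of $G_0(\dQ_p)$ has a unique generic member. A packet consists of supercuspidal representations if and only if it has a generic supercuspidal member. In that case its parameter is a sum of pairwise non-isomorphic irreducible conjugate-orthogonal representations of the Weil group of $F_p$. See \cite[Chapters 12, 13]{Rog90}, \cite{GRS97} and \cite{FGJR99}.
\end{enumerate}

Put $n(K_p)=1$, $n(\tilde K_p)=2$ and $n(\Iw_p)=3$. Theorem \ref{thm:intro} is the case $J=K_p$ of the following result.

\begin{theorem}\label{thm:main}
Let $p$ be inert in $F$, let $\ell\ne p$, and let $K^p$ be $\ell$-neat. Let $\pi$ be a stable $\xi$-cohomological cuspidal automorphic representation of $G(\dA)$ with nonzero $K^p$-fixed vectors, such that $\ol\rho=\ol\rho_\pi$ is absolutely irreducible. For $J\in\{K_p,\tilde K_p,\Iw_p\}$ the following are equivalent:
\begin{enumerate}
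\item $(\ol\rho(t)-1)^{n(J)}=0$ for all $t\in I_p$;
\item there is a $\xi$-cohomological cuspidal automorphic representation $\tilde\pi$ of $G(\dA)$ with $(\tilde\pi^\infty)^{K^pJ}\ne0$ and $\ol\rho_{\tilde\pi}\cong\ol\rho$.
\end{enumerate}
\end{theorem}

In the rest of the section $K^p$ and $\pi$ are as in the theorem. We assume nothing about $\ol\rho|_{I_p}$ unless we say so.

\subsection{The auxiliary prime and the Hecke algebra}
Let $\ol\rho^0$ be the reduction of $\rho_\pi^0$. We write $\adj$ for the adjugate of a matrix.

\begin{lem}\label{lem:q}
There are infinitely many inert primes $q$ with $\adj(1-\ol\rho^0(\Frob_q))\ne0$.
\end{lem}

\begin{proof}
There is an invertible matrix $Q$ with $\ol\rho^0(cgc)=Q^{-1}\,{}^t\ol\rho^0(g)^{-1}Q$ for all $g\in G_F$. Schur's lemma gives ${}^tQ=\pm Q$, and since the dimension is odd, $Q$ is symmetric. Put $R=\ol\rho^0(g)Q^{-1}$. Then
\[
\ol\rho^0((gc)^2)-1=(R-{}^tR)\,{}^tR^{-1}.
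\]
The matrix $R-{}^tR$ is alternating, so it has rank $0$ or $2$. If the rank were $0$ for all $g$, then $g\mapsto\ol\rho^0(g)^{-1}=\ol\rho^0(cgc)$ would be a homomorphism. The image of $\ol\rho^0$ would be abelian, contrary to irreducibility. So the rank is $2$ for some $g$, and then the adjugate is nonzero. Now apply Chebotarev's theorem over $\dQ$ to $gc$.
\end{proof}

Fix such a prime $q\nmid2p\ell$ at which $K^p$ is hyperspecial. Let $\Sigma$ be a finite set of primes containing $2,p,q,\ell$ and the primes ramified in $F$, outside which $K^p$ is hyperspecial. Let $\dT$ be the spherical Hecke algebra over $\cO$ away from $\Sigma$, and let $\fm\subset\dT$ be the maximal ideal attached to $\pi$. Choose a $K^p$-stable $\cO$-lattice $\xi_\cO$ in $\xi$, with reduction $\ol\xi$. For an open compact subgroup $J\subset G_p$ and a finite-dimensional smooth $k$-representation $\sigma$ of $J$, put
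\[
H(J,\sigma)=\rH^2(\Sh_{K^pJ},\sigma\otimes\ol\xi)_\fm,\qquad M(J,\sigma)=\rH^0(\Sh'_{K^pJ},\sigma\otimes\ol\xi)_\fm .
\]
We omit $\sigma$ when it is trivial. The functor $M(J,-)$ is exact, and $M(J)$ is the reduction of a lattice in a space of automorphic forms on $G'$. So by (A), \emph{statement (2) of Theorem \ref{thm:main} holds as soon as $M(J)\ne0$}.

Recall that $h(V)$ is the least $n\geq0$ with $\fm^nV=0$. It does not increase on passing to subquotients, and $h(\fm V)<h(V)$ if $0<h(V)<\infty$.

\subsection{Vanishing outside the middle degree}
The group theory in the next proof follows \cite[\S3]{Kos20}.

\begin{proposition}\label{prop:vanish}
Let $K=K^pJ$ and $L=\sigma\otimes\ol\xi$. Then $\rH^i_c(\Sh_K,L)_\fm\cong\rH^i(\Sh_K,L)_\fm$ for all $i$, and these groups vanish for $i\ne2$.
\end{proposition}

\begin{proof}
The Hecke eigensystems in the mod $\ell$ cohomology of the Borel--Serre boundary are attached to sums of three characters. This is shown in the proof of \cite[Lemma 4.2]{Fu22}, which follows \cite{NT16} and applies at any level. By Hochschild--Serre the same holds with coefficients in $L$. This proves the first assertion, and the vanishing for $i=0$.

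Suppose that $\rH^1(\Sh_K,L)_\fm\neq0$. Let $V$ be an irreducible $G_F$-submodule of $\rH^1(\Sh_K,L)[\fm]\otimes_kk^\ac$, and put $\omega=\ol\epsilon^{-1}$. By Lemma \ref{lem:split} and Chebotarev's theorem, for each $g\in G_F$ and each eigenvalue $\lambda$ of $g$ on $V$,
\begin{equation}\label{eq:divide}
(X-\lambda)(X-\omega(g)\lambda)\quad\text{divides}\quad\det(X-\ol\rho(g)).
\end{equation}
A cubic has at most one multiple root. So every $g\in\ker\omega$ has a single eigenvalue on $V$. The image of $\ker\omega$ in $\GL(V)$ is then an $\ell$-group modulo scalars, hence nilpotent. Its Sylow $\ell$-subgroup is normal in the image of $G_F$, so it is trivial because $V$ is irreducible. Thus $\ker\omega$ acts by scalars. As $G_F/\ker\omega$ is cyclic, $V$ is a character $\psi$. By \eqref{eq:divide} and the Brauer--Nesbitt theorem,
\[
\ol\rho\cong\psi\oplus\psi\omega\oplus\psi^{-2}\omega^{-1}\det\ol\rho,
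\]
a contradiction. The cases $i=3,4$ follow by Poincar\'e duality from the same argument for the contragredient of $\pi$.
\end{proof}

\subsection{Comparison with the inner form}\label{ss:compare}
By Proposition \ref{prop:vanish}, the $\cO$-module $\rH^2(\Sh_{K^pJ},\xi_\cO)_\fm$ is free, with reduction $H(J)$. By (A), it is a lattice in a sum of spaces $(\pi'^\infty)^{K^pJ}\otimes\rho_{\pi'}$ with $\ol\rho_{\pi'}\cong\ol\rho$, and
\begin{equation}\label{eq:dim}
\dim H(J)=3\dim M(J).
\end{equation}
Suppose that this lattice is nonzero, and let $\dT_J$ be the image of $\dT$ in its endomorphism ring. This is a reduced complete local ring. By Chebotarev's theorem it contains the traces of $\prod\rho_{\pi'}$ and the values of $z=\prod z_{\pi'}$. By \cite[Th\'eor\`eme 2]{Car94}, $\prod\rho_{\pi'}$ is conjugate to a representation $\rho_J:G_F\to\GL_3(\dT_J)$. By Nakayama's lemma, $\dT[G_F]\to\mathrm M_3(\dT_J)$ is surjective. Its kernel kills the lattice. So \emph{$\dT[G_F]$ acts on $H(J)$ through $\mathrm M_3(\dT_J)$}.

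\begin{proposition}\label{prop:compare}
For all $J$ and $\sigma$ the following hold.
\begin{enumerate}
\item If $x\in\cO[G_F]$ and $\ol\rho(x)=0$, then $xH(J,\sigma)\subset\fm H(J,\sigma)$.
\item Every element of $\dT$ which kills $M(J,\sigma)$ kills $H(J,\sigma)$. In particular $h(H(J,\sigma))\le h(M(J,\sigma))$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $H(J,\sigma)\neq0$. Let $J'=\ker\sigma$. By Hochschild--Serre and Proposition \ref{prop:vanish}, $H(J,\sigma)=(H(J')\otimes\sigma)^J$. So $\dT[G_F]$ acts on it through $\mathrm M_3(\dT_{J'})$. This gives (1).

Put $u=(\rho_{J'}\otimes z^{-1}\epsilon)(\Frob_q)$. By (B), the characteristic polynomial of $u$ is $(X-1)(X^2-aX+1)$ with $a=\tr u-1$. On each $\pi'$-component $\ang q^{-1}\Phi_q$ acts as $q^2u$, and $T_q$ acts as $q^2a+q-1$. Hence $D_q$ acts on the lattice of level $K^pJ'$, and so on $H(J,\sigma)$, as the matrix
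\[
q^2u^{-1}(u^2-au+1)=q^2u^{-1}\adj(1-u).
\]
By the choice of $q$, this matrix is nonzero modulo $\fm$. It therefore generates $\mathrm M_3(\dT_{J'})$ as a two-sided ideal. If $y\in\dT$ kills $M(J,\sigma)$, then $yD_q$ kills $H(J,\sigma)$ by Lemma \ref{lem:inert}. Since $y$ is central, $y$ kills $H(J,\sigma)$.
\end{proof}

\subsection{The monodromy operator}
Fix $t\in I_p$ whose image generates the maximal pro-$\ell$ quotient of $I_p$. We recall the monodromy filtration \cite[\S2]{Sai03}. Let $Y$ be strictly semistable of relative dimension $2$, with special fiber the union of $n$ smooth divisors. Then $I_p$ acts on the perverse sheaf $R\Psi k[2]$ through its pro-$\ell$ quotient, and $(t-1)^n=0$. The image of $(t-1)^{n-1}$ is the shifted constant sheaf on the intersection of all the divisors. Its kernel and cokernel are iterated extensions of shifted constant sheaves on the divisors and their intersections. For $n=2$, the graded pieces of $R\Psi k[2]$ are the shifted constant sheaves on the two divisors, and two copies of the one on their intersection. All of this commutes with \'etale pullback, so it is equivariant on our towers. Since $\ol\xi$ is lisse on the integral models, we may tensor throughout with $\ol\xi$.

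\begin{lem}\label{lem:monodromy}
Suppose that $M(K_p)=0$. Then the following hold as $\dT$-modules.
\begin{enumerate}
\item $(t-1)H(\tilde K_p)\cong M(K_p,\Omega)$. Moreover $\dim H(\tilde K_p)=\dim M(\tilde K_p)+2\dim M(K_p,\Omega)$.
\item If also $M(\tilde K_p)=0$, then $M(K_p,\Omega)=0$ and $(t-1)^2H(\Iw_p)\cong M(\Iw_p)$.
\item If $p$ is odd or $\ell=3$, then $M(\tilde K_p)$ is a subquotient of $H(K_p,\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof all cohomology groups are twisted by $\ol\xi$ and localized at $\fm$. Call an equivariant perverse sheaf \emph{concentrated} if its cohomology vanishes outside degree $0$. Concentrated objects are closed under extensions, and $\rH^0$ is exact on short exact sequences of them.

By Propositions \ref{prop:vanish} and \ref{prop:compare}, $S$ has no cohomology. So the only cohomology of $S^\#$ is $\rH^2=M(\tilde K_p)$. The groups $\rH^0$ and $\rH^2$ of $N$ are both $M(K_p)=0$, and its $\rH^1$ is $M(K_p,\Omega)$.

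(1) By Lemma \ref{lem:Stilde}, $Z_2$ has no cohomology, $Z_0$ has the cohomology of $S^\#$, and $Z_0\cap Z_2$ has that of $N$. So the kernel, image and cokernel of $t-1$ on $R\Psi k[2]$ are concentrated. By \eqref{eq:LS}, the image of $t-1$ on $H(\tilde K_p)$ is therefore the $\rH^1$ of $N$. Adding up the graded pieces gives the dimension formula.

(2) Now $H(\tilde K_p)=0$ by Proposition \ref{prop:compare}, so $M(K_p,\Omega)=0$ by (1). By Proposition \ref{prop:Fu}, the $Y_i$ and the $Y_{i,j}$ have no cohomology. So the kernel, image and cokernel of $(t-1)^2$ on $R\Psi k[2]$ are concentrated. The image of $(t-1)^2$ on $H(\Iw_p)$ is then the $\rH^0$ of $Y_{0,1,2}$, which is $M(\Iw_p)$.

(3) Punctual objects are concentrated, and so is $\cN$. By Proposition \ref{prop:X}, every subquotient of $\cX$ is concentrated. Hence the $\rH^0$ of $\delta$, which is $M(\tilde K_p)$, is a subquotient of the $\rH^0$ of $\cX$, which is $H(K_p,\Omega)$.
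\end{proof}

\subsection{Descent to Iwahori level}
Let $\cC$ be the set of irreducible cuspidal Deligne--Lusztig representations $-R_{\mathsf T}(\theta)$ of $\mathrm U_3(\dF_p)$ for which $\mathsf T$ is anisotropic and $\theta$ is in general position and of $\ell$-power order. It is in bijection with the set $\cS$ of three-element sets of $\ell$-power roots of unity on which $x\mapsto x^{-p}$ acts trivially or as a $3$-cycle. For $\tau\in\cC$, let $\pi_\tau$ be the compact induction of $\tau$ from $G_0(\dZ_p)$ to $G_0(\dQ_p)$. The $\pi_\tau$ are pairwise non-isomorphic irreducible supercuspidal representations. They are generic, by Mackey's formula and the genericity of $\tau$.

\begin{lem}\label{lem:types}
Suppose that $\pi_p|_{G_0(\dQ_p)}\cong\pi_\tau$ with $\tau\in\cC$, and that the central character of $\pi_p$ has $\ell$-power order on $O_{F_p}^\times$. Then $M(\Iw_p)\ne0$.
\end{lem}

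\begin{proof}
Extend $\tau$ to $K_p$ by the central character. Then $M(K_p,\sigma)\neq0$ for some irreducible constituent $\sigma$ of the reduction of $\tau^\vee$, and $\sigma$ is trivial on the center. On $\ell$-regular elements $R_{\mathsf T}(\theta^{-1})$ agrees with $R_{\mathsf T}(1)$, which is a combination of the three unipotent characters. So $\sigma$ is a constituent of $k[K_p/\Iw_p]$ or of $\Omega$. In the first case $M(\Iw_p)\ne0$ by exactness. In the second case $M(K_p,\Omega)\ne0$. By Lemma \ref{lem:monodromy}(2), one of $M(K_p)$ and $M(\tilde K_p)$ is then nonzero, and both embed in $M(\Iw_p)$.
\end{proof}

The depth zero packets are described explicitly in \cite{AL05}. We prove what we need by a counting argument which is independent of the residue characteristic.

\begin{lem}\label{lem:count}
Let $\Pi$ be an $L$-packet of $G_0(\dQ_p)$ consisting of supercuspidal representations. If its parameter maps $I_p$ to an $\ell$-group, then $\Pi$ contains $\pi_\tau$ for some $\tau\in\cC$.
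\end{lem}

\begin{proof}
We first show that there are at most $|\cS|$ such packets. Let $\phi$ be an irreducible summand of the parameter, of dimension $r$. It is tame, so the eigenvalues of $\phi(t)$ are distinct and form one orbit under $x\mapsto x^{p^2}$. By conjugate self-duality this orbit is stable under $x\mapsto x^{-p}$. So an $r$-cycle is a square, and $r$ is odd. The irreducible representations with the same restriction to inertia are the unramified twists of $\phi$. Exactly two of them are conjugate self-dual. They differ by the unramified quadratic character, so they have opposite signs. Thus $\phi$ is determined by the eigenvalues of $\phi(t)$. By (D), the eigenvalues of $t$ in the whole parameter form an element of $\cS$, which determines the parameter.

By (D) again, the $\pi_\tau$ lie in $|\cS|$ distinct packets, each consisting of supercuspidal representations. It remains to show that the parameter of $\pi_\tau$ maps $I_p$ to an $\ell$-group.

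Extend $\tau$ to $K_p$ with central character of $\ell$-power order. Choose a split prime $v\equiv1\bmod3\ell$. The integer $(v^2+v+1)/3$ is greater than $1$ and prime to $\ell(v-1)$. A character of $\dF_{v^3}^\times$ of this order gives a cuspidal representation $\tau_v$ of $\GL_3(\dF_v)$, which we inflate to $K_v$. Any irreducible representation of $G_v$ containing $\tau_v$ has a parameter which is irreducible modulo $\ell$. For small $K^{p,v}$, the group $K_p\times K_v$ acts freely on $G'(\dQ)\backslash G'(\dA^\infty)/K^{p,v}$. So there is an automorphic representation $\pi'$ of $G'$ of trivial weight which contains $\tau\otimes\tau_v$. Then $\ol\rho_{\pi'}$ is absolutely irreducible, and $\pi'_p$ restricts to $\pi_\tau$.

Apply Lemma \ref{lem:types} to the transfer of $\pi'$ to $G$, with its own level and maximal ideal. It shows that $\pi'$ is congruent to a representation with Iwahori-fixed vectors at $p$. By (B), $\ol\rho^0_{\pi'}(I_p)$ is unipotent. So the finite image of $I_p$ under the parameter of $\pi_\tau$ is an $\ell$-group.
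\end{proof}

\begin{proposition}\label{prop:Iw}
If $\ol\rho(I_p)$ is unipotent, then $M(\Iw_p)\ne0$.
\end{proposition}

\begin{proof}
By (B) we have $\rho_\pi^c\cong\rho_\pi^\vee\otimes z_\pi z_\pi^c\epsilon^{-2}$ and $\det\rho_\pi=z_\pi^2z_\pi^c\epsilon^{-3}$. So the reductions of $z_\pi z_\pi^c$ and $z_\pi^2z_\pi^c$ are trivial on $I_p$, and hence so is that of $z_\pi$. Therefore the central character of $\pi_p$ has $\ell$-power order on units, and the parameter of $\pi_p|_{G_0(\dQ_p)}$ maps $I_p$ to an $\ell$-group. By (A) we may replace $\pi_p$ by any member of its packet.

If the packet consists of supercuspidal representations, we apply Lemmas \ref{lem:count} and \ref{lem:types}. Otherwise we may take $\pi_p$ to be a subquotient of a principal series. The inducing character has $\ell$-power order on the maximal compact subgroup of the torus. So $\pi_p$ contains a character of $\Iw_p$ of $\ell$-power order. Such a character has trivial reduction, and therefore $M(\Iw_p)\ne0$.
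\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The model of level $K^pJ$ is strictly semistable with $n(J)$ divisors. So $(g-1)^{n(J)}$ kills its mod $\ell$ cohomology for every $g\in I_p$. If (2) holds, then $\ol\rho$ is a subquotient of this cohomology, and (1) follows.

Assume (1). We must show that $M(J)\ne0$. By Proposition \ref{prop:Iw}, $M(\Iw_p)\neq0$, which settles the case $J=\Iw_p$. If $M(K_p)\ne0$, then also $M(\tilde K_p)\ne0$ by (C), and we are done. So suppose that $n(J)\le2$ and $M(K_p)=0$.

We claim that $M(\tilde K_p)\ne0$. Otherwise Lemma \ref{lem:monodromy}(2) and Proposition \ref{prop:compare}(1) give
\[
0\neq M(\Iw_p)\cong(t-1)^2H(\Iw_p)\subset\fm H(\Iw_p).
\]
Then $h(M(\Iw_p))<h(H(\Iw_p))$, contrary to Proposition \ref{prop:compare}(2). This proves the claim, and settles the case $J=\tilde K_p$.

Now let $J=K_p$, so that $\ol\rho(t)=1$. We derive a contradiction. By \eqref{eq:dim}, $H(\tilde K_p)\neq0$. By Lemma \ref{lem:monodromy}(1) and Proposition \ref{prop:compare}(1),
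\[
M(K_p,\Omega)\cong(t-1)H(\tilde K_p)\subset\fm H(\tilde K_p).
\]
If $p$ is odd or $\ell=3$, we combine this with Lemma \ref{lem:monodromy}(3) and Proposition \ref{prop:compare}(2), and obtain
\[
h(M(\tilde K_p))\le h(H(K_p,\Omega))\le h(M(K_p,\Omega))<h(H(\tilde K_p))\le h(M(\tilde K_p)).
\]
This is absurd.

There remains the case $p=2$, $\ell\ge5$. Since $M(K_p)=0$, every $\pi'$ which contributes to $H(\tilde K_p)$ is ramified at $p$. By (C), inertia acts unipotently on $\rho_{\pi'}$, and a Frobenius lift at $p$ has eigenvalues $-2,1,-1/2$ on $\rho^0_{\pi'}$. These are distinct modulo $\ell$, so we can diagonalize this Frobenius lift over $\dT_{\tilde K_p}$. Only one ordered pair of eigenvalues has ratio $p^2=4$. By the tame relation, the matrix $\rho_{\tilde K_p}(t)-1$ therefore has at most one nonzero entry, and this entry lies in $\fm$. As a module over the matrix algebra, $H(\tilde K_p)$ has the form $V^{\oplus3}$ for a nonzero $\dT$-module $V$. So
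\[
\dim M(K_p,\Omega)=\dim(t-1)H(\tilde K_p)\le\dim\fm V<\tfrac13\dim H(\tilde K_p).
\]
But \eqref{eq:dim} and the dimension formula in Lemma \ref{lem:monodromy}(1) give $\dim M(K_p,\Omega)=\frac13\dim H(\tilde K_p)$. This contradiction completes the proof.
\end{proof}

\begin{remark}\label{rem:neat}
The hypothesis on $K^p$ cannot be omitted altogether. Let $\ell=2$ and $O_F^\times=\{\pm1\}$. As in the proof of Lemma \ref{lem:count}, there is a representation $\pi$ of trivial weight, unramified at $p$, with $\ol\rho_\pi$ absolutely irreducible. It has fixed vectors under some $K^p$ containing $-1$. Choose a Hecke character $\psi$ of $F$ which is unramified outside $p$, has $\psi_\infty(x)=x$, and restricts to an odd character of $2$-power order on $O_{F_p}^\times$.

The twist of $\pi$ by $\psi\circ(\det/\mu)$ has $K^p$-fixed vectors, and its residual representation is absolutely irreducible and unramified at $p$. However, $-1$ acts by $-1$ on its coefficient system, while $-1\in K^pK_p$. So no automorphic representation of that weight has level $K^pK_p$.
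\end{remark}

\end{document}
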